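\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\RR}{\mathcal R}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\en}[1]{\sqrt{-1}\,\partial #1\wedge\bar\partial #1}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{The Singular-Time Metric of a K\"ahler--Ricci Flow:\\ Intrinsic Distance and Sharp Volume Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the metric on the singular-time Gromov--Hausdorff limit of an arbitrary compact K\"ahler--Ricci flow, whether or not the volume collapses. It is the intrinsic distance of the limiting current on any Zariski open subset of the base of the contraction. If the contraction is generically a fiber bundle, the current is a continuous K\"ahler metric on such a subset, and the limit is its Riemannian completion.

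We also determine the volume of balls, up to constant factors, at all scales and times. The limit is Ahlfors regular, and the Hausdorff measure of each analytic subset is comparable to its degree. In the noncollapsed case, the $r$-neighborhood of the singular set has volume at most $Cr^4$, which is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

Two questions arise when a Ricci flow reaches its first singular time. One is whether the time slices converge as metric spaces. The other is whether the limiting distance can be recovered from the limiting tensor, or whether the degenerating region creates shortcuts that the tensor does not see. For the K\"ahler--Ricci flow, the first question has recently been settled. This paper answers the second with no assumption on the volume, and then determines the volume growth of the limit.

\medskip
\noindent\textbf{The singular-time limit and the limiting current.}

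Let $(X^n,(\omega_t)_{t\in[-1,0)})$ be a solution of $\partial_t\omega_t=-\Ric(\omega_t)$ on a compact connected K\"ahler manifold, with first singular time $0$. Put $g_t=2\omega_t(\cdot,J\cdot)$, and let $d_t$ be its distance. By Hacon--Xie \cite[Theorem 1.4]{HX}, there is a holomorphic surjection with connected fibers
\[
\pi:X\longrightarrow Y
\]
onto a normal compact K\"ahler space $(Y,\theta_Y)$ such that $\alpha:=\lim_{t\nearrow0}[\omega_t]=\pi^*[\theta_Y]$. Set $m=\dim Y$. The flow is volume-noncollapsed exactly when $m=n$. We assume $m\ge1$, since otherwise the limit is a point. The forms $\omega_t$ converge weakly to $\pi^*\omega_0$, where $\omega_0$ is a closed positive current on $Y$ with continuous local potentials.

The program of Song--Tian \cite[Section 6.2]{ST} predicts that $(X,d_t)$ converges to $Y$ with the metric defined by $\omega_0$. For $m=n$, Li--Zhang \cite[Theorem 1.1]{LZ1} proved that the Gromov--Hausdorff limit is unique and identified its regular part; see also \cite{ZZ}. Jian--Song then established a Type I bound for the scalar curvature \cite{JS1}. They deduced, for every $m$, that
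\begin{equation}\label{eq:JS}
d_t(x,x')\longrightarrow d_0(\pi(x),\pi(x'))\quad\text{uniformly on }X\times X,
\end{equation}
where $d_0$ is a metric inducing the analytic topology of $Y$ \cite[Theorem 1.2]{JS2}. Finally, for $m=n$, Li--Zhang \cite[Theorem A.1]{LZ2} showed that $(Y,d_0)$ is the completion of its smooth part. The corresponding result for immortal flows with semiample canonical bundle is due to Lee--Tosatti--Zhang \cite{LTZ}.

When $m<n$, the flow converges smoothly to a metric on no open subset of $X$, and $\omega_0$ is not known in general to be smooth anywhere. To our knowledge, $d_0$ has not been identified in this generality. We use the standard intrinsic distance from the theory of Dirichlet forms \cite{Stu}, which makes sense for currents. Throughout, a \emph{Zariski open} set $U\subset Y$ is the complement of a proper analytic subset containing the singularities of $Y$. For $y,y'\in U$, set
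\[
d_{U,\omega_0}(y,y'):=\sup\bigl\{u(y)-u(y')\ :\ u\in C^0(U)\cap W^{1,2}_{\rm loc}(U),\ \ \en{u}\le\omega_0\bigr\}.
\]
If $\omega_0$ is a continuous K\"ahler form on $U$, this is the length distance of the Riemannian manifold $(U,g_0)$, where $g_0=2\omega_0(\cdot,J\cdot)$.

\begin{theorem}[Identification of the limit]\label{thm:main}
For every such flow and every Zariski open set $U\subset Y$, we have $d_0=d_{U,\omega_0}$ on $U\times U$. Consequently,
\[
(X,d_t)\xrightarrow[t\nearrow0]{\mathrm{Gromov\text{--}Hausdorff}}\overline{(U,d_{U,\omega_0})}.
\]
\end{theorem}

For $m=n$, this recovers \cite[Theorem A.1]{LZ2}. The main task is to show that a function with $\en u\le\omega_0$ is $1$-Lipschitz for $d_0$. Heat flow and a Chern--Levine--Nirenberg inequality first give some Lipschitz constant. To reduce it to $1$, we blow up at an arbitrary point and restrict the inequality to complex orbits of the soliton vector field.

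The idea of combining holomorphic strips in a tangent flow with the Type I bound on the potential comes from \cite{LZ2}. There, the strips lie in a flat factor split off along a geodesic, and they produce short curves in the smooth locus. Our version requires neither a splitting nor a smooth locus.

\begin{theorem}[Riemannian completion]\label{thm:bundle}
Suppose that $\pi$ is a holomorphic fiber bundle over a Zariski open set $U$. Then $\omega_0$ is a continuous K\"ahler form on $U$, and $(Y,d_0)$ is the metric completion of $(U,g_0)$.
\end{theorem}

Such a set $U$ exists whenever the general fiber is infinitesimally rigid. This includes all flows with $n-m\le1$, and those whose general fiber is a projective space, a quadric, or a del Pezzo surface of degree at least five. The fibers over $Y\setminus U$ are arbitrary. Flows on Fano bundles were studied in \cite{SSW,FZ,JS3}, and we claim no novelty for the local estimates in that setting. The new point is the completion statement across the degenerate fibers.

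When the general fiber varies in moduli, we do not prove that $\omega_0$ is continuous on a Zariski open set, and we do not prove smoothness in any collapsed case. By Theorem \ref{thm:main}, this regularity question is all that separates our results from the smooth form of the Song--Tian prediction for the limit at the first singular time.

\medskip
\noindent\textbf{Volume growth and the size of the singular set.}

Let $B(y,r)$ and $B_t(x,r)$ denote balls in $(Y,d_0)$ and $(X,d_t)$, and let $|\cdot|_t$ be the volume of $g_t$. We write $a\asymp b$ if $C^{-1}b\le a\le Cb$ with $C$ depending only on the flow and on $\theta_Y$.

\begin{theorem}[Sharp volume growth]\label{thm:volume}
For all $y\in Y$, $x\in X$, $t\in[-1,0)$ and $r\in(0,1]$,
\[
\int_{B(y,r)}\omega_0^m\asymp r^{2m},\qquad
|B_t(x,r)|_t\asymp r^{2m}\min\{r^2,|t|\}^{\,n-m}.
\]
\end{theorem}

For $m=n$, this removes the $\ep$ from the lower bound $c_\ep r^{2n+\ep}$ used in \cite{LZ1}, which comes from the work of Guo--Phong--Song--Sturm \cite{GPSS} and others. Our lower bound is a special case of a Lelong inequality that holds uniformly over all subvarieties.

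\begin{theorem}[Analytic subsets]\label{thm:subvarieties}
Let $V\subset Y$ be an analytic subset of pure dimension $k$, and set $\deg V=\int_V\theta_Y^k$. With constants independent of $V$, for $y\in V$ and $r\in(0,1]$,
\begin{gather}
\int_{V\cap B(y,r)}\omega_0^k\ge c\,r^{2k},\label{eq:lelong}\\
\mathcal H^{2k}_{d_0}(V)\asymp\deg V,\qquad
\int_{\{d_0(\cdot,V)<r\}}\omega_0^m\le C\,r^{2(m-k)}\deg V.\label{eq:tube}
\end{gather}
\end{theorem}

The proof uses holomorphic peak functions, built by the method of Donaldson--Sun \cite{DS}. That method was adapted to finite-time singularities in \cite[Section 8]{JST} and in the local partial $C^0$ estimate of \cite{JS2}.

If $m=n$, the singular set of the limit is $\Sigma=\pi(\mathrm{Null}(\alpha))$ by \cite[Theorem 1.1]{LZ1}, and \cite[Theorem 1.2]{LZ1} bounds its Hausdorff dimension by $2n-4$. Since $\Sigma$ is the image of the exceptional set and $Y$ is normal, $\Sigma$ is analytic of dimension at most $n-2$. Applying Theorem \ref{thm:subvarieties} to its components gives the following.

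\begin{corollary}[Sharp codimension-four estimate]\label{cor:four}
Suppose that $m=n$, and let $k=\dim_\C\Sigma\le n-2$. Then $0<\mathcal H^{2k}_{d_0}(\Sigma)<\infty$, and for $r\le1$,
\[
\int_{\{d_0(\cdot,\Sigma)<r\}}\omega_0^n\le Cr^{2n-2k}\le Cr^4.
\]
\end{corollary}

The exponent $4$ is attained when $\pi$ is the blow-up of a submanifold of complex codimension two.

\medskip
\noindent\textbf{Organization of the paper.}

Section \ref{sec:2} states the known results that we use and proves a coarse Lipschitz estimate. Section \ref{sec:3} proves Theorem \ref{thm:main}, and Section \ref{sec:4} proves Theorem \ref{thm:bundle}. Section \ref{sec:5} constructs the peak functions and proves Theorems \ref{thm:volume} and \ref{thm:subvarieties}.

\section{Heat Kernel Estimates and the Limiting Current}\label{sec:2}

\subsection{Conventions and known estimates}

With our normalization, $\partial_tg_t=-2\Ric(g_t)$, and
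\[
\Delta=\tr_{\omega_t}\ddb,\qquad R=\tr_{\omega_t}\Ric(\omega_t),\qquad |\nabla u|^2=\tr_{\omega_t}(\en u)
\]
are the Riemannian quantities of $g_t$. In particular, $|\nabla u|\le1$ if and only if $\en u\le\omega_t$. Put $\Box=\partial_t-\Delta$ and $\theta=\pi^*\theta_Y$. We also regard $d_0$ as a pseudodistance on $X$. By \eqref{eq:JS}, $(Y,d_0)$ is a compact length space. Constants $c,C$ depend only on the flow and on fixed background choices, unless stated otherwise.

By \cite[Theorem 1.1 and Proposition 2.1]{JS1},
\begin{equation}\label{eq:typeI}
-C\le R\le C/|t|,\qquad \omega_t\ge c\,\theta.
\end{equation}
The second inequality gives $|\nabla\zeta|+|\Delta\zeta|\le C_\zeta$ for the pullback of any smooth function $\zeta$ on $Y$.

Write the conjugate heat kernel measures as
\[
d\nu_{x,t;s}=K(x,t;\cdot,s)\,dV_s=(4\pi(t-s))^{-n}e^{-f}dV_s .
\]
For $s<t<0$,
\begin{gather}
\int d_s(x,\cdot)^2\,d\nu_{x,t;s}\le C(t-s),\qquad \int|\nabla f|^2d\nu_{x,t;s}\le\frac C{t-s},\label{eq:moment}\\
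c\,e^{-Cd_t(x,x')^2/(t-s)}\le (t-s)^nK(x,t;x',s)\le Ce^{-c\,d_s(x,x')^2/(t-s)}.\label{eq:gauss}
\end{gather}
The estimates \eqref{eq:moment} are \cite[Lemma 4.1]{JS2} and \cite[Proposition 5.13]{Bam20a}. The upper bound in \eqref{eq:gauss} is \cite[Theorem 7.2]{Bam20a}, recentered at $x$ by \eqref{eq:moment}. For $x=x'$, the lower bound follows from Perelman's inequality $f\le\ell$ \cite{Per}, because \eqref{eq:typeI} bounds the reduced length $\ell$ of a constant curve. Zhang's gradient estimate \cite{Zha} extends it to $x\ne x'$.

Suppose that $\Box u=0$ and $|\nabla u|\le\Lambda$ at time $s$. Since $\Box|\nabla u|^2\le0$, \eqref{eq:moment} gives
\begin{equation}\label{eq:caloric}
|\nabla u|\le\Lambda,\qquad |u(x,t)-u(x,t')|\le C\Lambda|t-t'|^{1/2}\qquad(t,t'\ge s).
\end{equation}
Hence $\nu_{x,t;s}$ converges as $t\nearrow0$ to a conjugate heat flow $\nu_{x;s}=\nu_{x,0;s}$, and \eqref{eq:moment}--\eqref{eq:gauss} hold for $t=0$. Taking $u(\cdot,s)=d_s(x,\cdot)$ gives
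\begin{equation}\label{eq:mono}
d_s\le d_t+C\sqrt{t-s}\qquad(s<t\le0).
\end{equation}
We also use the noninflating and noncollapsing estimates (\cite[Theorem 8.1]{Bam20a} and \cite{Per})
\begin{equation}\label{eq:vol}
|B_t(x,r)|_t\le Cr^{2n}\quad(r>0),\qquad |B_t(x,r)|_t\ge cr^{2n}\quad(r\le\sqrt{|t|}),
\end{equation}
and the uniform Sobolev inequality for the metrics $|t|^{-1}g_t$ (\cite{Ye}; see \cite[Section 2]{JS2}).

\subsection{The potential}

Choose a volume form $\Omega$ with $\Ric(\Omega)=\omega_{-1}-\theta$, and write
\[
\omega_t=\theta+|t|\Ric(\Omega)+\ddb\varphi_t,\qquad \dot\varphi_t=\log(\omega_t^n/\Omega).
\]
Since $\ddot\varphi=-R$, \eqref{eq:typeI} shows that $\varphi_t$ converges uniformly to a continuous $\theta$-plurisubharmonic function $\varphi_0$. This function is constant on the fibers of $\pi$, so it descends to a $\theta_Y$-plurisubharmonic function on the normal space $Y$. Thus $\omega_0=\theta_Y+\ddb\varphi_0$. Put $T=\pi^*\omega_0$.

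Set $b_t=\varphi_0-\varphi_t-|t|\dot\varphi_t=-\int_t^0|s|R\,ds$. Then
\begin{equation}\label{eq:b}
T=\omega_t-|t|\Ric(\omega_t)+\ddb b_t,\qquad |b_t|\le C|t|.
\end{equation}

\begin{lemma}\label{lem:CLN}
Let $-1/2\le s<t<0$ and $\eta=\omega_t+\omega_{2s-t}$. For every Lipschitz function $\zeta$ on $X$ and every smooth closed positive $(n-1,n-1)$-form $S$,
\[
\int\zeta^2\,\eta\wedge S\le C\int\bigl(\zeta^2+|s|\,|\nabla\zeta|^2_{g_s}\bigr)\,\omega_s\wedge S.
\]
\end{lemma}

\begin{proof}
We have $\eta=2\omega_s+\ddb\psi$ with $\psi=\varphi_t+\varphi_{2s-t}-2\varphi_s$. Taylor's formula and \eqref{eq:typeI} give $|\psi|\le C|s|$. After adding a constant, $0\le\psi\le N:=C|s|$. Put
\[
A=\int\zeta^2\omega_s\wedge S,\qquad G=\int|\nabla\zeta|^2\omega_s\wedge S,\qquad E=\int\zeta^2\en\psi\wedge S.
\]
Since $\eta\ge0$, we have $\en\psi\le\frac12\ddb\psi^2+2N\omega_s$. Integration by parts and the Cauchy--Schwarz inequality give $E\le2N\sqrt{GE}+2NA$, and hence $E\le4N^2G+4NA$. A second integration by parts gives
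\[
\int\zeta^2\eta\wedge S\le2A+2\sqrt{GE}\le C(A+NG).\qedhere
\]
\end{proof}

\subsection{A coarse Lipschitz estimate}

Call a bounded function $u\in W^{1,2}(X)$ \emph{admissible} if $\en u\le T$.

\begin{proposition}\label{prop:coarse}
If $u$ is admissible, then $\bar u(x)=\lim_{s\nearrow0}\int u\,d\nu_{x;s}$ exists for every $x\in X$. With $C$ independent of $u$,
\begin{equation}\label{eq:coarse}
|\bar u(x)-\bar u(x')|\le C\bigl(d_t(x,x')+\sqrt{|t|}\bigr)\qquad(-1/4\le t\le0).
\end{equation}
If $u$ is the pullback of a continuous function over an open set $U\subset Y$, then $\bar u=u$ on $\pi^{-1}(U)$.
\end{proposition}

\begin{proof}
Let $s/2\le t'\le0$. Apply Lemma \ref{lem:CLN} with $S=\omega_s^{n-1}$ and $\zeta^2=K(x,t';\cdot,s)$, use \eqref{eq:moment}, and let $t\nearrow0$. Since $u$ is admissible, we obtain
\begin{equation}\label{eq:energy}
\int|\nabla u|_{g_s}^2\,d\nu_{x,t';s}\le C.
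\end{equation}
Put $u^s(x,t')=\int u\,d\nu_{x,t';s}$. The conjugate heat equation, \eqref{eq:energy} and \eqref{eq:moment} give
\[
|\partial_su^s(x,0)|=\Bigl|\int\langle\nabla u,\nabla f\rangle\,d\nu_{x;s}\Bigr|\le C|s|^{-1/2}.
\]
So $\bar u$ exists and $|\bar u-u^s(\cdot,0)|\le C\sqrt{|s|}$.

The function $u^s$ solves the heat equation with initial value $u$ at time $s$. By $\Box|\nabla u^s|^2\le0$ and \eqref{eq:energy}, $|\nabla u^s|\le C$ at time $s/2$. Then \eqref{eq:caloric} gives $|\bar u-u^s(\cdot,s/2)|\le C\sqrt{|s|}$. This proves \eqref{eq:coarse} for $t=s/2$, and the case $t=0$ follows by taking limits. The last assertion holds because $\pi_*\nu_{x;s}\to\delta_{\pi(x)}$, by \eqref{eq:moment} and \eqref{eq:JS}.
\end{proof}

\begin{corollary}\label{cor:compare}
For each $x\in X$, the function $d_0(x,\cdot)$ is admissible. Moreover,
\begin{equation}\label{eq:compare}
d_t-C\sqrt{|t|}\le d_0\le C\bigl(d_t+\sqrt{|t|}\bigr).
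\end{equation}
\end{corollary}

\begin{proof}
The functions $u_t=d_t(x,\cdot)$ satisfy $\en{u_t}\le\omega_t$. They are therefore bounded in $W^{1,2}(X,\omega_{-1})$, and they converge uniformly to $d_0(x,\cdot)$. The inequality passes to the limit by weak lower semicontinuity. Now apply \eqref{eq:mono} and Proposition \ref{prop:coarse}.
\end{proof}

\subsection{Tangent shrinkers}

The Nash entropy $\mathcal N_x(\tau)=\int f\,d\nu_{x;-\tau}-n$ is nonincreasing in $\tau$ and lies in $[-C,0]$ \cite{Bam20a}. Call a sequence $(x_i,\tau_i)$ with $\tau_i\searrow0$ \emph{pinched} if
\[
\mathcal N_{x_i}(\lambda\tau_i)-\mathcal N_{x_i}(\tau_i)\to0\qquad\text{for every }\lambda>0.
\]
This is automatic if $x_i$ is independent of $i$. Put $g^i_t=\tau_i^{-1}g_{\tau_it}$, and let $f^i_t$ be the potential of $\nu_{x_i;\tau_it}$.

We use Bamler's compactness theory in the following form. It combines the structure of limits with constant entropy \cite[Theorem 2.18]{Bam20b} with compactness under a scalar curvature bound \cite[Theorem 1.4]{Bam18}. The two limits agree because, by \eqref{eq:gauss}, \eqref{eq:vol} and \eqref{eq:compare}, the heat kernel measures give definite mass to every ball of fixed radius within bounded distance of $x_i$. For a fixed base point, see also \cite[Theorem 1.3]{JS2}.

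\begin{proposition}[Bamler]\label{prop:limit}
Along a subsequence of a pinched sequence, $(X,g^i_{-1},x_i)$ converges in the pointed Gromov--Hausdorff sense to a proper space $(Z,d,o)$. This space is the completion of a connected K\"ahler manifold $(\RR,g,J)$, which carries a smooth function $f$ such that the following hold.
\begin{enumerate}
\item[(a)] $\Ric+\nabla^2f=g/2$ and $R+|\nabla f|^2=f-\mu$, where $\mu$ is a constant. Moreover, $|\mu|\le C$, $0\le R\le C$, and $\int_\RR e^{-f}dV=(4\pi)^n$.
\item[(b)] In each bounded set, the $\ep$-neighborhood of $Z\setminus\RR$ has volume $O(\ep^3)$.
\item[(c)] There are embeddings $\Psi_{i,t}$ into $X$, defined on an exhaustion of $\RR\times(-\infty,0)$ and compatible with the Gromov--Hausdorff convergence at $t=-1$, such that locally smoothly in space and time
\[
\Psi_{i,t}^*\bigl(|t|^{-1}g^i_t,\,J,\,f^i_t\bigr)\to(g,J,f),\qquad |t|\,(\Psi_{i,t}^{-1})_*\partial_t\Psi_{i,t}\to-\nabla f.
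\]
\end{enumerate}
\end{proposition}

By \eqref{eq:gauss} and \eqref{eq:compare}, $f$ is bounded above and below by quadratic functions of $d(o,\cdot)$. Since $|\nabla f|^2\le f-\mu$, we obtain
\begin{equation}\label{eq:fgrowth}
c\,d(o,\cdot)-C\le2\sqrt{f-\mu}\le d(o,\cdot)+C,
\end{equation}
with constants that do not depend on the limit.

\section{Identification of the Singular-Time Distance}\label{sec:3}

\subsection{Complex orbits of the soliton vector field}

Let $Z$ be a limit as in Proposition \ref{prop:limit}. In this section we replace $f$ by $f-\mu$. The field $\nabla f$ is real holomorphic. For $p\in\RR$, let $\gamma_p(w)$, $w=\xi+\ii\eta$, be the holomorphic curve with
\[
\gamma_p(0)=p,\qquad \partial_\xi\gamma_p=\nabla f,\qquad \partial_\eta\gamma_p=J\nabla f.
\]
Along it,
\begin{equation}\label{eq:orbit}
\partial_\eta f=0,\qquad \partial_\xi f=|\nabla f|^2=f-R.
\end{equation}
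The next lemma follows an argument of Aizenman \cite{Aiz}.

\begin{lemma}\label{lem:orbits}
For almost every $p\in\RR$, the curve $\gamma_p$ is defined on all of $\C$.
\end{lemma}

\begin{proof}
Fix $\Lambda>0$. Let $E$ be the set of $p\in\{f<\Lambda\}$ for which the maximal disc of definition $D_p$ of $\gamma_p$, centered at $0$, has radius less than $\Lambda$. In this proof, constants may depend on $\Lambda$ and $Z$.

By \eqref{eq:orbit} and \eqref{eq:fgrowth}, the curves $\gamma_p|_{D_p}$, $p\in E$, are uniformly Lipschitz and stay in a fixed bounded set. By maximality, each one tends to $Z\setminus\RR$ at some point of $\partial D_p$. So for $p\in E$ and small $\ep$, the set of $w\in D_p$ with $d(\gamma_p(w),Z\setminus\RR)<C\ep$ has area at least $\ep^2$.

For fixed $w$ with $|w|<\Lambda$, the map $p\mapsto\gamma_p(w)$ is injective. Its Jacobian is bounded below, because $\operatorname{div}\nabla f=n-R$ and $\operatorname{div}J\nabla f=0$. Fatou's lemma, Fubini's theorem and Proposition \ref{prop:limit}(b) give $|E|\le\liminf_{\ep\to0}C\ep^{-2}\ep^3=0$.
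\end{proof}

\begin{proposition}\label{prop:static}
Let $u\in W^{1,2}_{\rm loc}(\RR)$ and $b\in L^\infty(\RR)$ satisfy $\en u\le\ddb(f+b)$. Suppose that for all $p,q\in\RR$,
\[
|b|\le C,\qquad |u(p)-u(q)|\le C(d(p,q)+1),\qquad |u(p)|\le C(d(o,p)+1).
\]
Then, for every $\delta\in(0,1/2)$ and almost every $p$,
\[
|u(p)|\le(1+C'\delta)\,d(o,p)+C_\delta,
\]
where $C'$ and $C_\delta$ do not depend on $Z$, $u$ or $b$, and $C'$ does not depend on $\delta$.
\end{proposition}

\begin{proof}
By \eqref{eq:orbit}, for $\xi\le0$,
\begin{equation}\label{eq:forbit}
0\le f(\gamma_p(w))-e^\xi f(p)\le C.
\end{equation}
The map $(p,w)\mapsto\gamma_p(w)$ is a holomorphic submersion on its open domain. Pull back the differential inequality and take its $w\bar w$ component. By Lemma \ref{lem:orbits} and Fubini's theorem, for almost every $p$ we have, as distributions on $\{\xi<0\}$,
\[
(\partial_\xi u)^2\le(\partial_\xi^2+\partial_\eta^2)(f+b)=e^\xi f(p)+(\partial_\xi^2+\partial_\eta^2)\tilde b .
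\]
Here $\tilde b=f+b-e^\xi f(p)$, so $|\tilde b|\le C$.

Choose $\beta\in C_c^\infty(0,\delta)$ with $\beta\ge0$ and $\int\beta=1$. Choose $\kappa\in C_c^\infty(-\infty,0)$ with $0\le\kappa\le1$ and $\kappa=1$ on $I=[-1/\delta,-\delta]$. Test the inequality against $e^{-\xi/2}\kappa(\xi)\beta(\eta)$. For $\tilde u(\xi)=\int u(\gamma_p(w))\beta(\eta)\,d\eta$, this gives
\[
\int_Ie^{-\xi/2}\,\tilde u'(\xi)^2\,d\xi\le2f(p)+C_\delta.
\]
Since $\int_Ie^{\xi/2}d\xi\le2$, it follows that
\[
|\tilde u(-\delta)-\tilde u(-1/\delta)|\le2\sqrt{f(p)}+C_\delta.
\]

For $\xi\le0$, the speed of $\gamma_p$ is at most $\sqrt{f(p)}$. Hence
\[
|u(p)-\tilde u(-\delta)|\le C\delta\sqrt{f(p)}+C.
\]
By \eqref{eq:forbit} and \eqref{eq:fgrowth},
\[
|\tilde u(-1/\delta)|\le Ce^{-1/(2\delta)}\sqrt{f(p)}+C.
\]
Adding the last three estimates and using \eqref{eq:fgrowth} proves the proposition.
\end{proof}

\subsection{The sharp Lipschitz estimate}

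\begin{theorem}\label{thm:lip}
If $u\in C^0(Y)$ and $u\circ\pi$ is admissible, then $u$ is $1$-Lipschitz for $d_0$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:coarse}, $u$ is Lipschitz. Since $(Y,d_0)$ is a length space, it suffices to show that if $y_i\to y$, $y_i\ne y$, and
\[
\frac{|u(y_i)-u(y)|}{d_0(y_i,y)}\to\lambda,
\]
then $\lambda\le1$.

Fix $L\ge1$, and choose $x\in\pi^{-1}(y)$ and $x_i'\in\pi^{-1}(y_i)$. Put
\[
\tau_i=L^{-2}d_0(y_i,y)^2,\qquad u_i=\tau_i^{-1/2}\bigl(u\circ\pi-u(y)\bigr).
\]
Let $Z$ be a limit of the pinched sequence $(x,\tau_i)$, and let $\omega^i=\tau_i^{-1}\omega_{-\tau_i}$. By \eqref{eq:b},
\[
\en{u_i}\le\omega^i-\Ric(\omega^i)+\ddb b^i,\qquad |b^i|\le C.
\]
Together with \eqref{eq:coarse}, this bounds $u_i\circ\Psi_{i,-1}$ in $W^{1,2}_{\rm loc}(\RR)$.

Pass to a subsequence such that these functions converge weakly in $W^{1,2}_{\rm loc}$ and almost everywhere, and such that $b^i\circ\Psi_{i,-1}$ converges weakly-$*$ to some $b$. Set $u_\infty=\limsup_i u_i\circ\Psi_{i,-1}$. The forms $\omega^i-\Ric(\omega^i)$ converge smoothly to $\ddb f$. By weak lower semicontinuity and \eqref{eq:coarse}, the pair $(u_\infty,b)$ satisfies the hypotheses of Proposition \ref{prop:static}, with constants independent of $L$.

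By \eqref{eq:mono}, a subsequence of $x_i'$ converges to a point $q\in Z$ with $d(o,q)\le L+C$. Choose $p\in\RR$ with $d(p,q)<1$ at which $u_i\circ\Psi_{i,-1}$ converges and Proposition \ref{prop:static} applies. Then \eqref{eq:coarse} gives
\[
\lambda L=\lim_i|u_i(x_i')|\le|u_\infty(p)|+C\le(1+C'\delta)(L+C)+C_\delta.
\]
Divide by $L$, and let $L\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U'\subset U$ be the Zariski open set of regular values of $\pi$ in $U$. Over $U'$, the condition $\en u\le\omega_0$ for $u\in W^{1,2}_{\rm loc}$ is equivalent to the same condition for $u\circ\pi$ and $T$. Recall that a proper analytic subset of a complex manifold is removable for bounded Sobolev functions of locally finite energy.

By Corollary \ref{cor:compare}, $u=d_0(y',\cdot)$ satisfies $\en u\le\omega_0$ on $U'$, and hence on $U$. Thus $d_0\le d_{U,\omega_0}$.

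Conversely, let $u$ be a competitor in the definition of $d_{U,\omega_0}$. After truncation, we may assume that $u$ is bounded. The energy of $u\circ\pi$ on $\pi^{-1}(U')$ is at most $C\int_XT\wedge\omega_{-1}^{n-1}$, so $u\circ\pi$ is admissible. By Proposition \ref{prop:coarse}, $u$ extends continuously to $Y$. Theorem \ref{thm:lip} now gives $d_{U,\omega_0}\le d_0$. The last assertion follows from \eqref{eq:JS}, since $U$ is dense in $Y$.
\end{proof}

\section{The Limiting Metric over the Locally Trivial Locus}\label{sec:4}

Theorem \ref{thm:bundle} follows from Theorem \ref{thm:main} and the next proposition.

\begin{proposition}
Let $U\subset Y$ be a coordinate ball with coordinates $z$, and suppose that $\pi^{-1}(U)\cong U\times X_*$ over $U$. Then $\omega_0$ is a continuous K\"ahler form on $U$. The components $\omega_t(\partial_{z^a},\partial_{\bar z^b})$ converge locally uniformly to those of $\pi^*\omega_0$.
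\end{proposition}

\begin{proof}
Regard $v\in\C^m$ as a holomorphic vector field on $U\times X_*$, and $\xi\in(\C^m)^*$ as a holomorphic one-form. Define Hermitian forms, depending on $(x,t)$, by
\[
A(v)=|v|^2_{\omega_t},\qquad Q(\xi)=|\xi|^2_{\omega_t}.
\]
The form $Q^*$ dual to $Q$ satisfies $Q^*\le A$.

\medskip
\noindent\textbf{Step 1: upper semicontinuity.}
Let $\sigma$ be either $v$ or $\xi$. Then $\Box|\sigma|^2=-|\nabla\sigma|^2$. On compact sets, $|\sigma|^2$ is uniformly bounded in $L^1(dV_t)$. Indeed, $dV_t\le C\,dV_{-1}$, $\int\omega_t\wedge\omega_{-1}^{n-1}\le C$, and $\omega_t\ge c\theta$. For a cutoff function $\zeta\in C_c^\infty(U)$,
\[
\Box(\zeta^2|\sigma|^2)\le-\tfrac12\zeta^2|\nabla\sigma|^2+C|\sigma|^2\mathbf 1_{\supp d\zeta}.
\]
Let $x$ lie over a compact subset of the interior of $\{\zeta=1\}$. By \eqref{eq:typeI} and \eqref{eq:gauss}, $K(x,t;\cdot,s)\le C$ over $\supp d\zeta$. Hence, for $s<t\le0$,
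\begin{equation}\label{eq:almostmono}
\frac d{ds}\int\zeta^2|\sigma|^2d\nu_{x,t;s}\le C-\frac12\int\zeta^2|\nabla\sigma|^2d\nu_{x,t;s}.
\end{equation}
It follows that $A$ and $Q$ are locally bounded, uniformly in time. Moreover, the averages of $\zeta^2A$ and $\zeta^2Q$ with respect to $\nu_{x;s}$ converge as $s\nearrow0$ to Hermitian forms $\bar A_x$ and $\bar Q_x$, and
\begin{equation}\label{eq:parallel}
\int_{-1}^0\!\int\zeta^2|\nabla\sigma|^2d\nu_{x;s}\,ds<\infty.
\end{equation}

Let $u$ solve the heat equation with initial value $\zeta^2|\sigma|^2$ at time $s$. Near the fiber through $x$, \eqref{eq:almostmono} gives $|\sigma|^2\le u+C|s|$. By \eqref{eq:caloric} and \eqref{eq:JS}, $u(x',t)\to u(x,0)$ as $(\pi(x'),t)\to(\pi(x),0)$. Letting $s\nearrow0$, we conclude that
\begin{equation}\label{eq:usc}
\limsup A\le\bar A_x,\qquad\limsup Q\le\bar Q_x\qquad\text{as }(\pi(x'),t)\to(\pi(x),0).
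\end{equation}

\medskip
\noindent\textbf{Step 2: $\bar A_x=\bar Q_x^*$.}
Take a limit $Z$ of a sequence $(x,\tau_i)$. The holomorphic vector fields $\tau_i^{1/2}v$ are bounded, and the holomorphic functions $\tau_i^{-1/2}(z-z(x))$ have bounded gradient. So they subconverge smoothly on $\RR$ to limits $v_\infty$ and $z_\infty$, with $dz_\infty(v_\infty)=v$.

By \eqref{eq:parallel}, $v_\infty$ and $dz_\infty$ are parallel. The limit measure has full mass, so $|v_\infty|^2=\bar A_x(v)$ and $|\xi\circ dz_\infty|^2=\bar Q_x(\xi)$. In particular, $\bar Q_x$ is positive definite, and $\bar A_x(v)-\bar Q_x^*(v)$ is the squared norm of the component of $v_\infty$ in $\ker dz_\infty$. Let $W$ be the real part of this component. It is parallel, and $Wz_\infty=0$.

Since $A$ is bounded, and the fibers have $d_t$-diameter at most $C\sqrt{|t|}$ by \eqref{eq:mono}, we have $d(o,\cdot)\le C(|z_\infty|+1)$. Therefore, for $0\le\chi\in C_c^\infty(\C^m)$, the vector field $\chi(z_\infty)(Wf)W$ is bounded and has bounded support. Since $\Ric(W,\cdot)=0$, its divergence is
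\[
\chi(z_\infty)\nabla^2f(W,W)=\tfrac12\chi(z_\infty)|W|^2.
\]
By Proposition \ref{prop:limit}(b), this divergence integrates to zero over $\RR$. Hence $W=0$.

\medskip
\noindent\textbf{Step 3: convergence.}
By \eqref{eq:usc}, Step 2 and $Q^*\le A$, we have $A(x',t)\to\bar A_x$ as $(\pi(x'),t)\to(\pi(x),0)$. Thus $\bar A_x$ is a continuous function of $\pi(x)$, and $A\to\bar A$ locally uniformly. Since $\omega_t\to\pi^*\omega_0$ weakly, $\bar A$ is the coefficient matrix of $\omega_0$. It is positive definite by \eqref{eq:typeI}.
\end{proof}

\section{Peak Functions and Volume Estimates}\label{sec:5}

Let $U\subset Y$ be a Stein open set, embedded in some $\C^N$, on which $\theta_Y=\ddb\rho$. Fix $U'\Subset U$. On $M=\pi^{-1}(U)$, put
\[
F_t=\rho+\varphi_t+|t|\dot\varphi_t,\qquad F_0=\rho+\varphi_0.
\]
Then $\ddb F_0=\omega_0$, and
\begin{equation}\label{eq:F}
\ddb F_t=\omega_t-|t|\Ric(\omega_t),\qquad\partial_tF_t=-|t|R,\qquad\Box F_t=-n,\qquad|F_t-F_0|\le C|t|.
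\end{equation}
Every holomorphic function on $M$ descends to $U$.

\subsection{Construction of peak functions}

\begin{lemma}\label{lem:sections}
Let $\tau$ be small, let $P$ be holomorphic on $M$, and put $v=|P|^2e^{-F_{-\tau}/\tau}$. With respect to the metric $\tau^{-1}g_{-\tau}$, for every $x\in\pi^{-1}(U')$,
\[
v(x)\le C\int_{B(x,1)}v\,dV,\qquad|\nabla\sqrt v|^2(x)\le C\int_Mv\,dV.
\]
\end{lemma}

\begin{proof}
Rescale the flow and $F$ so that $\tau=1$. By \eqref{eq:F}, $\Delta v\ge-Cv$. Moser iteration gives the first estimate over any $U''\Subset U$.

Now normalize $\int_Mv=1$ and fix $U'\Subset U''\Subset U$. For $t\in[-2,-1]$, set
\[
v=|P|^2e^{-F_t},\qquad \ell=\log v,\qquad Q=|\partial P-P\partial F_t|^2e^{-F_t}=v|\nabla\ell|^2 .
\]
Then $v\le C$ over $U''$. Where $P\neq0$, we have $\Box\ell=n$ and $\ell_{j\bar k}=-F_{j\bar k}$. The Bochner formula gives
\[
\Box v=nv-Q,\qquad
\Box Q=nQ-H^2-2v\,\ell_{j\bar k}\ell_{\bar j}\ell_k,\qquad
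H^2:=v\bigl(|\ell_{jk}+\ell_j\ell_k|^2+|\ell_{j\bar k}|^2\bigr).
\]
Also, $|\nabla v|^2=vQ$ and $|\nabla Q|^2\le2QH^2$.

Choose cutoff functions $\zeta_1,\zeta_2$ on $U''$ with $\zeta_2=1$ on $U'$ and $\zeta_1=1$ on $\supp\zeta_2$. Since $|\ell_{j\bar k}|\le C(1+|\Ric|)$, we obtain
\[
\Box(\zeta_1^2v)\le C-\tfrac12\zeta_1^2Q,\qquad
\Box(\zeta_2^2Q)\le C|\Ric|\,\zeta_2^2Q+C\zeta_1^2Q.
\]
These inequalities extend across $\{P=0\}$ by continuity. For $t_0\in[-2,-1)$ and $C_1$ large, the function $G=(t-t_0)\zeta_2^2Q+C_1\zeta_1^2v$ therefore satisfies
\[
\Box G\le C+C|\Ric|\,G\quad\text{on }X\times[t_0,-1],\qquad G(\cdot,t_0)\le C.
\]
Since $\Box R=2|\Ric|^2$ and $|R|\le C$, the Cauchy--Schwarz inequality gives
\[
\int_{t_0}^t\!\int|\Ric|\,d\nu_{x,t;s}\,ds\le C\sqrt{t-t_0}.
\]
Duhamel's formula now yields $\sup G\le C+C\sqrt{-1-t_0}\,\sup G$. Fixing $t_0$ close enough to $-1$, we conclude that $4|\nabla\sqrt v|^2=Q\le C$ over $U'$ at time $-1$.
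\end{proof}

\begin{proposition}\label{prop:peak}
There is $A\ge1$ such that, for every $\ep>0$, there exist $l_0$ and $\tau_0>0$ with the following property. For all $y\in U'$ and $\tau'\le\tau_0$, there are a positive integer $l\le l_0$ and a holomorphic function $P$ on $U$ such that, with $\tau=\tau'/l$,
\begin{equation}\label{eq:peak}
A^{-1}e^{-Ad_0(y,\cdot)^2/\tau}-\ep\ \le\ |P|^2e^{-F_0/\tau}\ \le\ Ae^{-d_0(y,\cdot)^2/(A\tau)}+\ep\qquad\text{on }U'.
\end{equation}
\end{proposition}

\begin{proof}
The constant $A$ is fixed in Step 3 and does not depend on $\ep$. Suppose that the assertion fails for some $\ep$. Then there are $y_i\in U'$ and $\tau_i'\to0$ for which no $l\le i$ works. Choose $x_i\in\pi^{-1}(y_i)$. The entropy is bounded and monotone, so by the pigeonhole principle there are integers $j_i\ge0$ with $2^{j_i}\le\sqrt i$ such that $(x_i,\tau_i)$ is pinched, where $\tau_i=2^{-j_i}\tau_i'$. Let $Z$ be a limit. It suffices to find a fixed $l$ such that \eqref{eq:peak} can be achieved with $\tau=\tau_i/l$ along a subsequence.

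Let $\delta>0$ be small. By Proposition \ref{prop:limit}(b), \eqref{eq:vol} and \eqref{eq:fgrowth}, there is $\zeta\in C_c^\infty(\RR)$ with $0\le\zeta\le1$ and
\[
\int_\RR\bigl(|\nabla\zeta|^2+(1-\zeta)^2\bigr)e^{-f}dV\le\delta^2.
\]
Let $D\subset\RR$ be a smooth compact domain containing $\supp\zeta$ in its interior. For fixed $t$ and large $i$, we have $\Psi_{i,t}(D)\subset M$.

\medskip
\noindent\textbf{Step 1: removing the holonomy.}
Put $H^i_t=\tau_i^{-1}F_{\tau_it}-|t|f^i_t$ and $d^c=\ii(\bar\partial-\partial)$. By \eqref{eq:F} and Proposition \ref{prop:limit}(a),(c), after pulling back by $\Psi_{i,t}$,
\[
dd^cH^i_t\to0,\qquad\partial_tH^i_t\to-R+f-|\nabla f|^2=\mu
\]
locally smoothly in space and time. Choose loops $\gamma_1,\dots,\gamma_q$ that form a basis of $H_1(D;\mathbb Z)$ modulo torsion, and set
\[
a_{ij}(t)=\frac12\int_{\gamma_j}\Psi_{i,t}^*d^cH^i_t.
\]
Cartan's formula shows that $a_{ij}'(t)\to0$ as $i\to\infty$, locally uniformly in $t$. After passing to a subsequence, $a_{ij}(-1)$ converges modulo $2\pi$ to some $a_j$. Given $\delta'>0$, Dirichlet's theorem provides an integer $l\ge1$ such that every $la_j$ is within $\delta'$ of $2\pi\mathbb Z$.

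For large $i$, the form $\beta_i=\frac l2\Psi_{i,-1/l}^*d^cH^i_{-1/l}$ then has periods within $2\delta'$ of $2\pi\mathbb Z$, and $d\beta_i\to0$ smoothly. By Hodge theory on $D$, it differs by at most $C_D\delta'$ in $C^0$ from a closed form with periods in $2\pi\mathbb Z$. Write this closed form as $d\vartheta_i$ with $\vartheta_i:D\to\mathbb R/2\pi\mathbb Z$.

From now on, let $\tau=\tau_i/l$ and $f_i=f^i_{-1/l}$. We use the metric $\tau^{-1}g_{-\tau}$ and identify $D$ with $\Psi_{i,-1/l}(D)$. If $\delta'$ is small, the function $E=\exp(\frac l2H^i_{-1/l}+\ii\,\vartheta_i)$ satisfies
\[
|E|^2e^{-F_{-\tau}/\tau}=e^{-f_i},\qquad|\bar\partial E|\le\delta|E|\qquad\text{on }D.
\]

\medskip
\noindent\textbf{Step 2: solving the $\bar\partial$-equation.}
The manifold $M$ is weakly pseudoconvex. By \eqref{eq:F},
\[
\Ric(\omega_{-\tau})+\ddb(F_{-\tau}/\tau)=\omega_{-\tau}/\tau.
\]
H\"ormander's estimate \cite[Chapter VIII]{Dem} gives a holomorphic function $P$ on $M$ with
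\[
\int_M|P-\zeta E|^2e^{-F_{-\tau}/\tau}dV\le C\int_M|\bar\partial(\zeta E)|^2e^{-F_{-\tau}/\tau}dV\le C\delta^2.
\]
Both $e^{-f_i}$ and $e^{-f}$ have total mass $(4\pi)^n$, so $\int_X(1-\zeta)^2e^{-f_i}dV\le2\delta^2$ for large $i$. Hence $v=|P|^2e^{-F_{-\tau}/\tau}$ satisfies
\begin{equation}\label{eq:L2}
\|\sqrt v-e^{-f_i/2}\|_{L^2(M)}\le C\delta.
\end{equation}

\medskip
\noindent\textbf{Step 3: pointwise bounds.}
Let $x\in\pi^{-1}(U')$ and $r=d_0(x_i,x)/\sqrt\tau$. By \eqref{eq:gauss} and \eqref{eq:compare}, on the unit ball about $x$,
\[
\lambda:=ce^{-Cr^2}\le e^{-f_i/2}\le Ce^{-cr^2}.
\]
Lemma \ref{lem:sections} and \eqref{eq:L2} give $v(x)\le Ce^{-cr^2}+C\delta^2$.

Suppose that $\sqrt{v(x)}<\lambda/4$. The gradient estimate, applied over a slightly larger set than $U'$, gives $\sqrt v\le\lambda/2$ on a ball of radius $c\lambda$ about $x$. Then \eqref{eq:vol} and \eqref{eq:L2} force $\lambda^{2n+2}\le C\delta^2$. So in either case,
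\[
v(x)\ge\lambda^2/16-C\delta^{2/(n+1)}.
\]
Since $|F_0-F_{-\tau}|\le C\tau$, these bounds give \eqref{eq:peak} with a uniform constant $A$, once $\delta$ is small in terms of $\ep$. This is the desired contradiction.
\end{proof}

\subsection{The uniform Lelong inequality}

\begin{proof}[Proof of \eqref{eq:lelong}]
We may assume $k\ge1$. By compactness of $Y$, we may also assume that $y$ lies in a fixed compact subset of $U'$ and that $r$ is small. Choose $L_1$, then $L>L_1$, and then $\ep$ so that
\begin{gather*}
Ae^{-L_1^2/A}\le\frac1{64A},\qquad \frac{L^2}A>AL_1^2+2\log(2A)+3,\\
\ep\le\min\Bigl\{\frac1{64A},\ \frac{e^{-AL^2}}{2A},\ Ae^{-L^2/A}\Bigr\}.
\end{gather*}
Apply Proposition \ref{prop:peak} at $y$ with $\tau'=r^2/L^2$ to obtain $\tau$ and $P$. Put
\[
\varrho=d_0(y,\cdot)/\sqrt\tau,\qquad B=\{\varrho<L\}\subset B(y,r),\qquad S=\{\varrho=L_1\},\qquad v=|P|^2e^{-F_0/\tau}.
\]
On $\overline B$, the function $P$ has no zeros. The function $\phi=-\log v$ satisfies
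\begin{equation}\label{eq:phi}
\ddb\phi=\omega_0/\tau,\qquad\varrho^2/A-\log(2A)\le\phi\le A\varrho^2+\log(2A).
\end{equation}
Moreover, $v(y)\ge1/(2A)$, while $v\le1/(32A)$ on $S$.

For $y'\in S$, apply Proposition \ref{prop:peak} at $y'$ with $\tau'=\tau$. We obtain an integer $q\le l_0$ and a function $P'$; put $v'=|P'|^2e^{-qF_0/\tau}$. The function
\[
h=v(y)^{q/2}P'/P^q
\]
is holomorphic on $B$, and $|h|^2=v'\,(v(y)/v)^q$. Consequently,
\[
|h|\le C\ \text{ on }B,\qquad|h(y)|^2\le\frac1{32A},\qquad|h(y')|^2\ge\frac1{2A}.
\]
Thus $|h-h(y)|^2>1/(8A)$ near $y'$. By compactness of $S$, finitely many such functions $h_j$ give a plurisubharmonic function
\[
\psi_1=\max_j\log|h_j-h_j(y)|^2
\]
on $B$, with $\psi_1\le C_1$ on $B$ and $\psi_1\ge-C_1$ on $S$. The constant $C_1$ is uniform; in particular, it does not depend on the number of functions.

Let $z$ be the ambient coordinates centered at $y$. Near $y$, we have $\psi_1\le\log|z|^2+O(1)$. For $N_1$ large, the function $\psi=\max\{\psi_1,\frac12\log|z|^2-N_1\}$ satisfies the same two bounds as $\psi_1$. It is continuous away from $y$, and it equals $\frac12\log|z|^2-N_1$ near $y$.

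Set $\tilde\psi=\psi/C_1+AL_1^2+\log(2A)+2$. By \eqref{eq:phi} and the choice of $L$, we have $\tilde\psi>\phi$ on $S$ and $\tilde\psi<\phi$ near $\partial B$. Hence
\[
\Theta=\begin{cases}\tilde\psi&\text{on }\{\varrho\le L_1\},\\ \max\{\tilde\psi,\phi\}&\text{on }\{L_1\le\varrho<L\}\end{cases}
\]
is plurisubharmonic on $B$ and agrees with $\phi$ outside a compact subset. By Stokes' theorem for Monge--Amp\`ere operators \cite[Chapter III]{Dem},
\[
\tau^{-k}\int_{V\cap B}\omega_0^k=\int_{V\cap B}(\ddb\Theta)^k.
\]
The mass of the right-hand measure at $y$ is a dimensional constant times $C_1^{-k}$ times the Lelong number of $V$ at $y$. That Lelong number is at least $1$. Since $\tau\ge r^2/(l_0L^2)$, this proves \eqref{eq:lelong}.
\end{proof}

\subsection{Volume of balls and of analytic subsets}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
The lower bound for $\int_{B(y,r)}\omega_0^m$ is \eqref{eq:lelong} with $V=Y$. For the upper bound, we may assume that $r$ is small. Let $s=-r^2$ and $x\in\pi^{-1}(y)$. By \eqref{eq:compare}, $\pi^{-1}(B(y,r))\subset B_s(x,Cr)$.

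Apply Lemma \ref{lem:CLN} successively with $S=\eta^j\wedge\omega_s^{n-1-j}$ for $j=m-1,\dots,0$. At each step, use a cutoff function between concentric $g_s$-balls whose radii differ by $r$. Together with \eqref{eq:vol}, this gives
\[
\int_{\pi^{-1}(B(y,r))}\omega_t^m\wedge\omega_s^{n-m}\le C\,|B_s(x,C'r)|_s\le Cr^{2n}\qquad(s<t<0).
\]
The local potentials of $\omega_t$ converge uniformly, so $\omega_t^m\to T^m$ weakly, and the same bound holds with $T$ in place of $\omega_t$. On every smooth fiber, $\int\omega_s^{n-m}=c_0|s|^{n-m}$ for a fixed $c_0>0$. Since $\omega_0^m$ puts no mass on proper analytic subsets, integration along the fibers gives $\int_{B(y,r)}\omega_0^m\le Cr^{2m}$.

For the second assertion, we may assume that $|t|$ is small. Let $r_t=C_2\sqrt{|t|}$ with $C_2$ large. By \eqref{eq:compare}, for every $x'\in X$,
\[
B_t(x',\sqrt{|t|})\subset\pi^{-1}\bigl(B(\pi(x'),r_t)\bigr)\subset B_t(x',2r_t).
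\]
So by \eqref{eq:vol}, the preimage of every $r_t$-ball has volume $\asymp|t|^n$.

Suppose that $r\ge2r_t$. By the first assertion, a $d_0$-ball of radius comparable to $r$ has packing and covering numbers $\asymp(r/r_t)^{2m}$ at scale $r_t$. By \eqref{eq:compare},
\[
\pi^{-1}\bigl(B(\pi(x),r/2)\bigr)\subset B_t(x,r)\subset\pi^{-1}\bigl(B(\pi(x),Cr)\bigr).
\]
Hence $|B_t(x,r)|_t\asymp r^{2m}|t|^{n-m}$. For $r\le2r_t$, the assertion follows from \eqref{eq:vol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subvarieties}]
It remains to prove \eqref{eq:tube}. We have $\int_V\omega_0^k=\deg V$. By \eqref{eq:lelong}, a maximal $r$-separated subset of $V$ therefore has at most $Cr^{-2k}\deg V$ points. This gives $\mathcal H^{2k}_{d_0}(V)\le C\deg V$. The balls of radius $2r$ about these points cover $\{d_0(\cdot,V)<r\}$, so Theorem \ref{thm:volume} gives the bound on the volume of this set.

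Finally, since $\omega_t\ge c\theta$, the ambient coordinates of a fixed finite cover of $Y$ are Lipschitz for $d_0$ on slightly smaller sets. Wirtinger's formula in these charts gives $\deg V\le C\,\mathcal H^{2k}_{d_0}(V)$.
\end{proof}

\end{document}
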